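\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb}
\newcommand{\A}{\mathbf A}\newcommand{\R}{\mathbf R}\newcommand{\C}{\mathbf C}
\newcommand{\Z}{\mathbf Z}\newcommand{\Q}{\mathbf Q}
\newcommand{\cL}{\mathcal L}\newcommand{\cH}{\mathcal H}\newcommand{\cK}{\mathcal K}
\newcommand{\cC}{\mathcal C}\newcommand{\cO}{\mathcal O}\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}\newcommand{\fm}{\mathfrak m}\newcommand{\fn}{\mathfrak n}
\newcommand{\fS}{\mathfrak S}\newcommand{\Sha}{\mathrm{III}}
\newcommand{\Pic}{\operatorname{Pic}}\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Ad}{\operatorname{Ad}}\newcommand{\Lie}{\operatorname{Lie}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\sub}[1]{\par\bigskip\noindent{\bf #1}\quad}
\newenvironment{stm}[1]{\par\medskip\noindent{\bf #1}\quad\itshape}{\par\medskip}
\newcommand{\pf}{\noindent{\em Proof.} }
\newcommand{\eop}{\hfill$\Box$\par}

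\title{Height zeta functions of compactified\\ reductive group bundles over flag varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

\sub{1.1}
Let $Y$ be a smooth projective variety over a number field $F$, let $L$ be a big line bundle on $Y$, and let $H_\cL$ be the height given by an adelic metrization $\cL$ of $L$. To a dense open subset $Y^o$ one attaches
$$N(\cL,B)=\#\{y\in Y^o(F): H_\cL(y)\le B\},\qquad Z(\cL,s)=\sum_{y\in Y^o(F)}H_\cL(y)^{-s}.$$
Write $a=a(L)$ for the least real number such that $a[L]+[K_Y]$ lies in the effective cone $\Lambda_{\rm eff}(Y)$. Write $b=b(L)$ for the codimension of the smallest face containing this class. The conjectures of \cite{FMT,BM,Pe,BT3} predict, in favourable cases, that $N(\cL,B)\sim cB^a(\log B)^{b-1}$, and they give a recipe for $c$.

Strauch and Tschinkel \cite[Theorem 5.6]{ST} proved such a formula, and continued $Z(\cL,s)$ to the left of $a$, for toric bundles over flag varieties. In their theorem the torus and the group are split, $L$ carries one particular metrization, and there is no error term. Chambert-Loir and Tschinkel \cite{CT1}, again for split tori, obtained a power saving and identified $c$ for $L=-K_Y$. These results extend those for flag varieties \cite{FMT} and toric varieties \cite{BT1,BT2}.

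Wonderful compactifications of adjoint groups were treated in \cite{STT,GMO}. Recently Takloo-Bighash, Tanimoto and Tschinkel \cite{TTT} proved the anticanonical asymptotic, without error term, for compactifications of solvable groups, of semi-simple groups, and of certain spherical spaces with reductive stabilizer. Bundles over flag varieties appear among their examples.

In this paper the fibre may be a compactification of any reductive group. Nothing is assumed split, and all big line bundles and all metrics are allowed.

\sub{1.2}
Let $G$ be a semi-simple simply connected $F$-group, $P=MU$ a parabolic $F$-subgroup and $W=P\backslash G$. Let $R$ be a connected reductive $F$-group. The group $R^\natural=(R\times R)/Z(R)$ acts on $R$ by $x\cdot(r,r')=r^{-1}xr'$. Let $X$ be a smooth projective toroidal $R^\natural$-equivariant compactification of $R$, and let
$$\eta:P\to R^\natural$$
be a homomorphism whose image contains the derived group of $R^\natural$. We put
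$$Y=X\times^PG,\qquad Y^o=R\times^PG,$$
and assume $\dim Y>0$. This is a spherical variety for $Z(R)^\circ\times G$. There are three basic examples.
\begin{itemize}
\item If $R$ is a torus, then $R^\natural=R$ and $\eta$ is arbitrary. We obtain a model of every horospherical variety with a rational point in its open orbit.
\item If $G=P=R^{\rm sc}\times R^{\rm sc}$, then $Y=X$.
\item For $G={\rm SL}_m\times{\rm SL}_n$ and $R={\rm PGL}_r$ one obtains as $Y^o$ the variety of $m\times n$ matrices of rank $r$ modulo scalars.
\end{itemize}
Call a metrization {\em H\"older} if it is locally constant at the finite places and H\"older continuous at the infinite ones. The metrizations of \cite{ST} are H\"older.

\begin{stm}{Theorem 1.2}
Let $L$ be any big line bundle on $Y$ and $\cL$ any adelic metrization of $L$.

a) There is a non-zero finite measure $\nu_\cL$ on $Y(\A)$ such that, for every continuous function $f$ on $Y(\A)$,
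$$\sum_{y\in Y^o(F),\ H_\cL(y)\le B}f(y)=\Big(\int f\,d\nu_\cL+o(1)\Big)\frac{B^a(\log B)^{b-1}}{a\,(b-1)!}.$$

b) If $\cL$ is H\"older, then for some $\delta>0$ the function $Z(\cL,s)$ is meromorphic in $\Re s>a-\delta$ and of polynomial growth in vertical strips. Its only pole there is $s=a$, of order $b$. Moreover
$$N(\cL,B)=B^aQ(\log B)+O(B^{a-\delta})$$
with a polynomial $Q$ of degree $b-1$.

c) If $aL+K_Y$ has Iitaka dimension zero, $\nu_\cL$ is given by the Tamagawa-type formula (\ref{const}). In general it is a convergent sum of such measures over the fibres of a fibration of $Y^o$ (Theorem 6.5). For $L=-K_Y$ the constant and the limit distribution are those predicted by Peyre.
\end{stm}

The theorem carries over to all equivariant compactifications of $Y^o$ (Corollary 6.6). In particular it holds for all projective horospherical varieties over number fields, split or not, whose open orbit has a rational point. We do not reach arbitrary spherical varieties, and we do not make $\delta$ explicit.

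\sub{1.3}
In \cite{ST}, Poisson summation along the fibres expresses $Z$ through Eisenstein series twisted by characters. For non-abelian $R$ the same procedure would lead to Eisenstein series induced from the entire spectrum of $R$. We avoid these.

After smoothing and unfolding, $Z$ becomes an integral over $M(F)\backslash M(\A)^1$ of a product of two functions. The first is the automorphic kernel of the height on $R$. We continue it by means of bounds for Hecke operators, in the spirit of \cite{STT,GMO}. The second is a Laplace transform of the constant term of a compactly supported function. We continue it by means of equidistribution of horospheres, a tool used for counting on flag varieties in \cite{MS,HS}.

Both continuations grow in the cusps of $M$. An interpolation argument shows that, near the domain of convergence, the first remains integrable against a fixed power of the norm, while the second grows like an arbitrarily small power. Their product can therefore be integrated.

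\sub{1.4}
Sections 2 and 3 deal with the base and the fibre. Section 4 describes the geometry of $Y$ and gives the integral formula. In Section 5 we prove the meromorphic continuation and reduce Theorem 1.2 to the computation of $\nu_\cL$, which is carried out in Section 6. Two auxiliary results are proved in Sections 7 and 8.

\bigskip\noindent{\bf Some notations.}\quad
A bar denotes base change to $\bar F$, and $\Gamma={\rm Gal}(\bar F/F)$. At a finite place $v$ we use the usual symbols $\cO_v,\varpi_v,q_v$.

For a connected $F$-group $H$ let $X^*(H)$ be its group of $F$-characters and $[H]=H(F)\backslash H(\A)$. We write $|h|^\mu=|\mu(h)|_\A$ and extend this to $\mu\in X^*(H)_\C$. The common kernel is $H(\A)^1$. For reductive $H$ we have $H(\A)=H(\A)^1\times A_H$, where $A_H$ is the identity component of the real points of the maximal $\Q$-split central torus of ${\rm Res}_{F/\Q}H$. Adelic groups carry Tamagawa measures, and $A_H$ and $X^*(H)_\R$ carry the measures normalized by $X^*(H)$. Then $\tau(H)={\rm vol}\,[H]^1$ equals $|\Pic H|/|\Sha^1(H)|$ (\cite[10.1]{Sa}, \cite{Ko}). For reduction theory, approximation theorems and Galois cohomology we refer to \cite{PR}.

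A {\em test function} on $Y(\A)$ is a function which is smooth on $Y(F_\infty)$ and depends on $Y(\A_f)$ only through a finite partition into open sets, its {\em level}. Its $C^n$-norm is $\|f\|_n$. H\"older functions are defined likewise.

The letters $C$ and $\delta$ denote large and small positive constants which may change from line to line. Constants may depend on levels. Real parts of complex variables are confined to bounded sets. Inequalities between vectors are meant coordinatewise.

We use two known facts.

\medskip\noindent
(S) Given $n$ and a compact open subgroup $K_f\subset H(\A_f)$, there are finitely many left invariant differential operators $\partial_k$ on $H(F_\infty)$ and functions $\beta_k\in C^n_c(H(F_\infty))\otimes{\bf 1}_{K_f}$ such that
$$\Phi(h)=\sum_k\int_{H(\A)}(\partial_k\Phi)(hh')\beta_k(h')\,dh'$$
for all smooth right $K_f$-invariant $\Phi$. (Cut off a fundamental solution of a high power of an elliptic operator.)

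\medskip\noindent
($\tau$) Let $H$ be simply connected and $F$-simple. There is an integer $m_0$ such that, for every place $v$ and every isotropic almost simple factor $H_0$ of $H_{F_v}$, the $m_0$-th tensor power of $L^2_0([H])$ is a tempered representation of $H_0(F_v)$. See \cite{Cl}, and \cite[Theorem 1.11 and \S3]{GMO} for the uniformity in $v$. By \cite{CHH}, matrix coefficients of spherical unit vectors are then at most $\Xi^{1/m_0}$, where $\Xi$ is the Harish-Chandra function. At infinite places one obtains exponential mixing for smooth vectors.

\section{Generalized flag varieties}

\sub{2.1}
The fundamental weights $\omega_\alpha$ of the simple roots $\alpha$ outside $\bar M$ form a basis of $X^*(\bar P)=\Pic\bar W$. They span the effective cone and are permuted by $\Gamma$. Let $I_W$ be the set of orbits. The orbit sums $\omega_i$ form a basis of $X^*(P)=\Pic W$, which we use as coordinates.

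The sections of the bundle $L_\lambda$ are the functions with $\sigma(pg)=\lambda(p)^{-1}\sigma(g)$. The anticanonical class is $2\rho_P=\sum\kappa_i\omega_i$, with $\kappa_i>0$. The map $G\to W$ has local sections in the Zariski topology. Since $M_{\rm der}$ is simply connected and $M^{\rm ab}$ is a quasi-trivial torus, $\Pic P=0$ and $\tau(M)=1$.

Choose a maximal compact subgroup $K$ with $G(\A)=P(\A)K$ and put $|pk|^\lambda=|p|^\lambda$. For $\gamma\in G(F)$, the number $|\gamma|^{-\lambda}$ is the height of $P\gamma$ for a smooth metrization of $L_\lambda$. Normalize $dk$ by $dg=|m|^{-2\rho_P}du\,dm\,dk$. Gauge forms are multiplicative and $\Pic\bar W=X^*(\bar M)$, so the image of $dk$ on $W(\A)$ is the Tamagawa measure of $W$ in the sense of \cite{Pe}.

\sub{2.2}
Fix a Siegel set $\fS\subset M_{\rm der}(\A)$, whose finite components lie in a compact set, and a matrix norm $\|m\|\ge1$ at the infinite places. Small positive powers of $\|m\|$ are integrable over $\fS$. There is a compact $\Omega\subset M(\A)^1$ such that $M(\A)^1=M(F)\fS\Omega$ and
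$$\int_{[M]^1}\Phi\ll\int_\Omega\int_\fS\Phi(m\omega)\,dm\,d\omega\qquad(\Phi\ge0).$$
For $t\in\R^{I_W}$ define $a(t)\in A_M$ by $|a(t)|^{\omega_i}=e^{-t_i}$. Write $G=G'\times G''$, where $G''$ is the product of the $F$-simple factors contained in $P$.

Let $\varphi\in C^n_c([G])$ be invariant under an open subgroup of $G(\A_f)$. Put
$$\varphi_U(g)=\int_{[U]}\varphi(ug)\,du,\qquad\varphi'(g)=\int_{[G']}\varphi(g'g)\,dg',$$
$$\cC(\varphi,\lambda;g)=\int_{\R^{I_W}}\varphi_U(a(t)g)\,e^{-\langle\lambda,t\rangle}dt\qquad(g\in M(\A)^1K).$$
The heights $|\gamma|^{-\omega_i}$ are bounded below. Hence the integrand vanishes unless $t\ge-C$, and the integral converges for $\Re\lambda>0$. We prove the following in Section 8.

\begin{stm}{Proposition 2.2}
Let $n$ be large enough. For every $\beta>0$ there is $\delta>0$ such that, for $m\in\fS$ and $c\in\Omega K$, the function $\prod_i\lambda_i\cdot\cC(\varphi,\lambda;mc)$ is holomorphic in $\Re\lambda>-\delta$ and is $\ll(1+\|\lambda\|)^{|I_W|}\|m\|^\beta$. Its value at $\lambda=0$ is $\varphi'(mc)$.
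\end{stm}

\section{Compactifications of reductive groups}

\sub{3.1}
Toroidal means that $X$ maps to the wonderful compactification of $R_{\rm ad}$. We recall some consequences of the local structure theorem \cite[\S6.2]{BK}.

The variety $\bar X$ corresponds to a regular $\Gamma$-stable fan subdividing the cone of dominant cocharacters of $\bar R$. Its boundary has strict normal crossings, with components $D_e$ indexed by the primitive generators $e$ of the rays. Write a dominant cocharacter as $\lambda=\sum n_e(\lambda)e$, using the cone which contains it. Then the points of $R(\cO)\lambda(\varpi)R(\cO)$ meet $D_e$ with multiplicity $n_e(\lambda)$. This holds for complete discrete valuation rings $\cO\supset\bar F$, and for $\cO=\cO_v$ at almost all $v$. An invariant volume form on $R$ has a pole of order $\kappa_e=1+\langle2\rho_R,e\rangle$ along $D_e$.

Let $I_X$ be the set of $\Gamma$-orbits of the $e$. For $i\in I_X$ let $D_i=\sum_{e\in i}D_e$ and $\kappa_i=\kappa_e$, and let $F_i$ be the field of definition of some $e\in i$. Put $\fm=X^*(R)_\R$ and $v_i(\mu)=\langle\mu,e\rangle$.

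Fix smooth metrizations of the bundles $\cO(D_i)$, and let $\|1_{D_i}\|$ be the product over all places of the norms of the canonical section. For a test function $f$ on $X(\A)$, $z\in\C^{I_X}$ and $\mu\in\fm_\C$ define
$$\Psi(x)=f(x)\,|x|^\mu\prod_{i\in I_X}\|1_{D_i}(x)\|^{\kappa_i+z_i}\quad(x\in R(\A)),\qquad w_i=z_i+v_i(\mu).$$
The divisors $D_i$ are stable under $R\times R$, and this has three consequences. First, $\Psi$ is bi-invariant under an open subgroup of $R(\A_f)$ depending only on the level. Second, left and right derivatives of $\Psi$ have the same shape, with $f$ replaced by test functions depending polynomially on $z$ and $\mu$. Third, if $f=1$, translation by elements of a compact set changes $|\Psi|$ by a bounded factor.

\sub{3.2}
Let $R_j$ be the $F$-simple factors of $R^{\rm sc}$, and let $\varrho$ be the action of $R(\A)$ on $\cH=L^2(R(F)A_R\backslash R(\A))$. Averaging over $[R_j]$ is the orthogonal projection onto the $R_j(\A)$-invariants. These projections commute with each other and with $\varrho$. Hence $\cH=\bigoplus_J\cH_J$, where the functions in $\cH_J$ have average zero over $[R_j]$ for $j\in J$ and are $R_j(\A)$-invariant for $j\notin J$.

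We say that $i\in I_X$ {\em meets} $J$ if $e\in i$ pairs non-trivially with a root of some $R_j$, $j\in J$. For a good place $v$ and a Frobenius-fixed dominant $\lambda$, let $T_{\lambda,v}$ be the average of $\varrho$ over $R(\cO_v)\lambda(\varpi_v)R(\cO_v)$.

\begin{stm}{Lemma 3.2}
There is $\theta>0$ with the following property for almost all $v$. If $i$ meets $J$ and $e\in i$ is Frobenius-fixed, then $T_{e,v}$ has norm $\ll q_v^{-\theta}$ on $\cH_J$.
\end{stm}

\pf Choose $j\in J$ and an almost simple factor $H_0$ of $R_j$ over $F_v$ having a root which pairs non-trivially with $e$. Let $K_1=H_0(\cO_v)$ and let $K_2$ be its conjugate by $e(\varpi_v)$. A root subgroup shows that $[K_2:K_1\cap K_2]\ge q_v$. Let $p_1,p_2$ be the projections onto the vectors fixed by $K_1,K_2$. Then
$$\|T_{e,v}\|^2\le\|p_1p_2\|^2=\|p_1p_2p_1\|\le q_v^{-1}+\sup_{h\in K_2\setminus K_1}\|p_1\varrho(h)p_1\|.$$
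Restriction to the orbits of $R_j(\A)$ embeds $\cH_J$, as a representation of $H_0(F_v)$, in a direct integral of twists of $L^2_0([R_j])$ by automorphisms. By $(\tau)$ the last norm is at most $\Xi(h)^{1/m_0}$. Macdonald's formula gives $\Xi(h)\ll q_v^{-1/4}$ for $h\notin K_1$. \eop

\sub{3.3}
Choose a $z$-extension $1\to Z\to\tilde R\to R\to1$. Thus $Z$ is a central quasi-trivial torus, $\tilde R_{\rm der}=R^{\rm sc}$, and $\tilde R\to R$ is onto on adelic points and on points over any field. The cocharacters of $\bar Z$ form a permutation module, so the $e$ have $\Gamma$-equivariant lifts $\tilde e$.

Put $R^{(J)}=\tilde R/\prod_{j\notin J}R_j$ and $T=R^{(\emptyset)}=\tilde R^{\rm ab}$. The natural map
$$[\tilde R]\Big/\prod_{j\notin J}R_j(\A)\to[R^{(J)}]$$
is surjective by Kneser's theorem and real approximation. It is injective by the Hasse principle for simply connected groups. So $\cH_J$ is a space of functions on $[R^{(J)}]$. It is a Hilbert sum of eigenspaces $\cH_{J,\chi}$, where $\chi$ runs over automorphic characters of $Z(R^{(J)})^\circ$ trivial on $A_{R^{(J)}}$.

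If $i$ does not meet $J$, then $\tilde e$ is central in $R^{(J)}$ and defines a homomorphism ${\rm Res}_{F_i/F}{\bf G}_m\to Z(R^{(J)})^\circ$. Pulling back $\chi$ gives a Hecke character $\chi_i$ of $F_i$ which is trivial on $\R_{>0}$. Hence $L(\chi_i,s)$ is entire unless $\chi_i=1$.

\begin{stm}{Lemma 3.3}
$\Psi$ is integrable for $\Re w>0$. There are $\delta$ and $n$ with the following property. Let $\phi\in\cH$ have a given level and a finite $n$-th Sobolev norm $\|\phi\|_{n,2}$. Then $\prod_{i\in I_X}w_i\cdot\varrho(\Psi)\phi$ is holomorphic for $\Re w>-\delta$, of norm
$$\ll\|f\|_0\,(1+\|w\|)^C\,\|\phi\|_{n,2}.$$
Its component in $\cH_{J,\chi}$ vanishes on the hyperplane $w_i=0$, unless $i$ does not meet $J$ and $\chi_i=1$.
\end{stm}

\pf Let $S$ be a large finite set of places. Up to a constant, $\varrho(\Psi)$ is a product of commuting operators $\varrho(\Psi_S)\prod_{v\notin S}A_v$. Since the boundary has normal crossings, $\|\Psi_S\|_{L^1}\ll\|f\|_0$ for $\Re w>-1/2$.

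For $v\notin S$ the double coset of $\lambda$ has volume $q_v^{\langle2\rho_R,\lambda\rangle}(1+O(q_v^{-1}))$ relative to $R(\cO_v)$, uniformly in $\lambda$. For $\Re w>-1/8$ the Cartan decomposition gives
\begin{align*}
A_v&=\sum_\lambda(1+O(q_v^{-1}))\,q_v^{-\sum_en_e(\lambda)(1+w_e)}\,T_{\lambda,v}\\
&=1+\sum_eq_v^{-1-w_e}T_{e,v}+O(q_v^{-3/2})
\end{align*}
on $R(\cO_v)$-fixed vectors. Here $\lambda$ and $e$ are Frobenius-fixed, $w_e=w_i$ for $e\in i$, and the term $\lambda=0$ is exactly $1$. The same computation proves the integrability of $\Psi$.

The fixed $e\in i$ correspond to the places of $F_i$ of degree one over $v$. If $i$ does not meet $J$, then $T_{e,v}$ acts on the fixed vectors of $\cH_{J,\chi}$ as the value of $\chi_i$ on a uniformizer at that place. So by Lemma 3.2, on these vectors,
$$A_v\prod_{i\ \text{not meeting}\ J}L_v(\chi_i,1+w_i)^{-1}=1+O(q_v^{-1-\theta+\delta}+q_v^{-3/2})$$
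for $\Re w>-\delta$, uniformly in $\chi$. If $\delta<\theta$, the product over $v\notin S$ is a bounded holomorphic operator.

The conductors of the $\chi_i$ which occur are bounded. By the convexity bound, $w_iL^S(\chi_i,1+w_i)$ is holomorphic and $\ll(1+|w_i|+\|\chi_\infty\|)^C$. It vanishes at $w_i=0$ if $\chi_i\ne1$. When we sum the squared norms over $\chi$, the powers of $\|\chi_\infty\|$ are absorbed by $\|\phi\|_{n,2}$. \eop

\sub{3.4}
For $r,r'\in R^{\rm sc}(\A)$ and $\Re w>0$ consider the kernel of $\varrho(\Psi)$,
$$\cK(f,z,\mu;r,r')=\sum_{x\in R(F)}\int_{A_R}\Psi(r^{-1}xar')\,da.$$
Put $\tilde\cK=\prod_{i\in I_X}w_i\cdot\cK$. Let $\fS_R$ be a Siegel set for $R^{\rm sc}$.

\begin{stm}{Proposition 3.4}
There are $\beta,\delta>0$ such that $\tilde\cK$ is holomorphic in $(z,\mu)$ for $\Re w>-\delta$. For every $N$ there are $n$ and $C$ such that, in this domain,
$$\int_{\fS_R\times\fS_R}|\tilde\cK|\,(\|r\|\|r'\|)^\beta\,dr\,dr'\ll\|f\|_n\,(1+\|z\|)^C(1+\|\mu\|)^{-N}.$$
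\end{stm}

\pf Apply (S) on both sides to write $\Psi=\sum_k\beta_k*\Psi_k*\beta_k'$, where the $\Psi_k$ are derivatives of $\Psi$. Then
\begin{equation}\label{kernel}
\cK=\sum_k\langle\varrho(\Psi_k)\phi'_{k,r'},\phi_{k,r}\rangle.
\end{equation}
Here $\phi_{k,r}$ and $\phi'_{k,r'}$ are periodizations of fixed compactly supported functions translated to $r$ and $r'$. Their Sobolev norms are $\ll\|r\|^C$ and $\ll\|r'\|^C$. Lemma 3.3 continues $\tilde\cK$ to a domain $\Re w>-\delta_0$ and gives
\begin{equation}\label{point}
|\tilde\cK|\ll\Delta\cdot(\|r\|\|r'\|)^{C_0},\qquad\Delta=\|f\|_n(1+\|z\|+\|\mu\|)^C.
\end{equation}

Now let $\Re w\ge\epsilon>0$. Let $\Psi^+$ and $\cK^+$ be formed with $f=1$, $\Re z$ and $\Re\mu$, so that $|\cK|\le\|f\|_0\cK^+$. The integral of $\cK^+$ over $[R]/A_R$ in either variable is $\|\Psi^+\|_{L^1}$. Moreover $\cK^+$ changes by a bounded factor when that variable is multiplied by an element of a compact neighbourhood of $1$. Averaging over this neighbourhood shows that the integral of $\cK^+$ over $[R^{\rm sc}]$ in either variable is $\ll_\epsilon1$. Choose $\beta$ such that $\|r\|^{4\beta}$ is integrable over $\fS_R$. Since $(\|r\|\|r'\|)^{2\beta}\le\|r\|^{4\beta}+\|r'\|^{4\beta}$, we obtain
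\begin{equation}\label{mean}
\int_{\fS_R\times\fS_R}|\tilde\cK|\,(\|r\|\|r'\|)^{2\beta}\ll_\epsilon\Delta.
\end{equation}
Note that $\beta$ does not depend on $\epsilon$.

Put $c=2(C_0+\beta)/\delta_0$ and $\delta=\min(\delta_0/4,\beta/2c)$. For $\Re w>-\delta$ consider
$$\zeta\mapsto e^{\zeta^2}\,\tilde\cK(f,z+(\zeta,\dots,\zeta),\mu;r,r')\,(\|r\|\|r'\|)^{\beta+c\zeta}$$
on the strip $-\delta_0/2\le\Re\zeta\le2\delta$, with values in $L^1$ of any compact part of $\fS_R\times\fS_R$. Its norm is $\ll\Delta$ on the left edge by (\ref{point}) and on the right edge by (\ref{mean}). The three lines theorem at $\zeta=0$ bounds the integral in the proposition by $O(\Delta)$.

Finally, for $\xi\in\Lie A_R$, integration by parts gives $\langle\mu,\xi\rangle\cK(f)=\cK(f_\xi)$. Here $f_\xi$ is a test function which is affine in $z$ and independent of $\mu$. Repeating this gives the decay in $\mu$. (Smooth metrics are used in the same way in \cite{CT2}.) \eop

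\sub{3.5}
Projecting the vectors in (\ref{kernel}) to $\cH_J$ gives a decomposition $\cK=\sum_J\cK_J$. In each variable, $\cK_J$ has average zero over $[R_j]$ for $j\in J$. By Lemma 3.3, it has no pole along $w_i=0$ if $i$ meets $J$.

The space $\cH_\emptyset$ is spanned by the characters $\chi$ of the compact abelian group $R(F)A_RR^{\rm sc}(\A)\backslash R(\A)$. Hence
\begin{equation}\label{abelian}
\cK_\emptyset=\frac1{\tau(R)}\sum_\chi\int_{R(\A)}\Psi(x)\chi(x)\,dx.
\end{equation}
By the same lemma, this series may be continued term by term after multiplication by $\prod w_i$. Only terms with $\chi_i=1$ have a pole along $w_i=0$.

\section{Twisted products}

\sub{4.1}
We write $x\cdot p$ for $x\cdot\eta(p)$. The points of $Y$ are the classes $[x,g]$, with $[x,pg]=[x\cdot p,g]$. The projection $\pi:Y\to W$ is Zariski locally trivial. Hence $Y^o(F)$ consists of the points $[x,\gamma]$, where $x\in R(F)$ and $\gamma$ runs over representatives of $P(F)\backslash G(F)$.

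The hypothesis on $\eta$ implies that $U$ acts trivially on $X$ and that $Z(M)^\circ$ acts through $Z(R)^\circ$. It also gives a decomposition
$$M_{\rm der}=R^{\rm sc}\times R^{\rm sc}\times M_0,\qquad x\cdot(r,r',m_0)=r^{-1}xr'.$$
We take $\fS$ and $\|m\|$ to be products with respect to it.

For $\mu\in X^*(R)$ define $\eta^*\mu\in X^*(P)$ by $\mu(x\cdot p)=\mu(x)\,\eta^*\mu(p)$. For $i\in I_W$ let $v_i(\mu)$ be the $i$-th coordinate of $-\eta^*\mu$. With $I=I_X\sqcup I_W$ we now have a linear map $v:\fm\to\R^I$ and a vector $\kappa\in\R^I$ with $\kappa>0$. We write $D_i$ also for $D_i\times^PG$, and put
$$\psi(z)=\sum_{i\in I_X}z_i[D_i]+\sum_{i\in I_W}z_i[\pi^*L_{\omega_i}].$$

\sub{4.2}
The following extends \cite[Proposition 4.2]{ST}.

\begin{stm}{Proposition 4.2}
a) Let $I_W\subset I'\subset I$ and $Y'=Y\setminus\bigcup_{i\notin I'}D_i$. Then
$$X^*(R)\xrightarrow{\ v\ }\Z^{I'}\xrightarrow{\ \psi\ }\Pic Y'\to\Pic R\to0$$
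is exact. In particular $\Pic(Y)_\R=\R^I/v(\fm)$.

b) $\Lambda_{\rm eff}(Y)=\psi(\R^I_{\ge0})$.

c) $-[K_Y]=\psi(\kappa)$.
\end{stm}

\pf a) The units on $R\times G$ are the constant multiples of characters of $R$. For the $P$-torsor $R\times G\to Y^o$, \cite[6.10]{Sa} gives the exact sequence
$$X^*(R)\to X^*(P)\to\Pic Y^o\to\Pic R\to\Pic P=0.$$
A character $\mu$ is a rational section of $\pi^*L_{\eta^*\mu}$ with divisor $\sum_{i\in I_X}v_i(\mu)D_i$. Adding the boundary divisors gives the claim.

b) One inclusion is clear. Since $\Pic R$ is finite, it suffices to consider an effective class $\psi(z)$ with $z$ integral. We work over $\bar F$. The space $H^0(\bar X,\sum z_iD_i)$ is a sum of full spaces of matrix coefficients of irreducible representations $\sigma$ of $\bar R$. Each summand is irreducible under $\bar P$.

Therefore, for some $\sigma$, the bundle has a non-zero section of the form $(x,g)\mapsto{\rm tr}(\sigma(x)u(g))$. Such sections are permuted by $G$. Hence the values $u(1)$ form a non-zero $P$-stable subspace of ${\rm End}(\sigma)$, and we may assume $u(1)={\rm id}$. With $n=\dim\sigma$ and $\mu=\det\sigma$, the function $\mu(x)\det u(g)$ is a non-zero section of $\psi(nz)$. It follows that $nz_e+\langle\mu,e\rangle\ge0$ for all $e$ and that $nz_W-\eta^*\mu$ is dominant. Replacing $\mu$ by its average over $\Gamma$ gives $nz+v(\mu)\ge0$.

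c) The invariant volume form on $R$ is $R^\natural$-invariant. It defines a rational section of $K_{Y/W}$ with divisor $-\sum_{i\in I_X}\kappa_iD_i$. \eop

\sub{4.3}
Fix smooth metrizations of the bundles $\cO_Y(D_i)$. For $z=(z_X,z_W)\in\C^I$ and $(x,g)\in R(\A)\times G(\A)$ put
$$h_z(x,g)=|g|^{z_W}\prod_{i\in I_X}\|1_{D_i}([x,g])\|^{z_i}.$$
For a rational point $y=[x,\gamma]$ let $H_z(y)=h_z(x,\gamma)^{-1}$. For a function $f$ on $Y(\A)$ let
$$Z(f,z)=\sum_{y\in Y^o(F)}f(y)H_{\kappa+z}(y)^{-1}.$$
If $\psi(\ell)=[L]$, then on $Y^o(F)$
\begin{equation}\label{ratio}
H_\cL^{-1}=u\,H_\ell^{-1},
\end{equation}
where $u$ is a positive continuous function on $Y(\A)$, the ratio of two metrics. It is H\"older if $\cL$ is.

\sub{4.4}
Let $f$ be a test function. Put $\Phi(x,g)=f([x,g])h_{\kappa+z}(x,g)$ and
$$\Theta(f,z;g)=\sum_{\gamma\in P(F)\backslash G(F)}\ \sum_{x\in R(F)}\Phi(x,\gamma g),$$
$$\cK(f,z,\mu;g)=\sum_{x\in R(F)}\int_{A_R}\Phi(xa,g)\,|a|^\mu\,da.$$
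For $m=(r,r',m_0)\in\fS$ and $c\in\Omega K$ we have
\begin{equation}\label{fibre}
\cK(f,z,\mu;mc)=\cK(f_c,z_X,\mu;r,r')
\end{equation}
in the notation of 3.4. Here $f_c(x)$ is $f([x,c])$ multiplied by powers of ratios of metrics on $X$. It is a test function whose level can be chosen independently of $c$. It is holomorphic in $z$, and $\|f_c\|_n\ll(1+\|z\|)^n\|f\|_n$.

\begin{stm}{Proposition 4.4}
For $\Re z>0$ the series $Z(f,z)$ converges absolutely. For $\varphi$ as in 2.2,
$$\int_{[G]}\Theta\varphi=\frac1{(2\pi)^{\dim\fm}}\int_{i\fm}\int_K\int_{[M]^1}\cK(f,z,\mu;mk)\,\cC(\varphi,z_W-\eta^*\mu;mk)\,dm\,dk\,d\mu.$$
Moreover, for any $n$, $Z(f,z)$ is a finite sum of integrals $\int\Theta(f_k,z)\varphi_k$. The $\varphi_k\in C_c^n([G])$ depend only on the level. The $f_k$ arise from $f$ by differential operators with coefficients polynomial in $z$.
\end{stm}

\pf The element $a(t)$ acts on $X$ as multiplication by some $a_t\in A_R$, with $|a_t|^\mu=e^{-\langle\eta^*\mu,t\rangle}$. Unfolding gives
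$$\int_{[G]}\Theta\varphi=\int_K\int_{[M]^1}\int_{\R^{I_W}}\sum_{x\in R(F)}\Phi(xa_t,mk)\,\varphi_U(a(t)mk)\,e^{-\langle z_W,t\rangle}dt\,dm\,dk.$$
Take first $f=1$, real $z>0$, and $\varphi\ge0$ with $\varphi(1)>0$. Translation by a compact set changes $\Phi$ by a bounded factor. Hence $Z(1,z)\ll\int\Theta\varphi$, and the inner sum is $\ll\cK(1,z,0;mk)$. The integral is finite by Proposition 3.4 and the support condition $t\ge-C$. This proves absolute convergence.

In general, Mellin inversion on $A_R$ gives
$$\sum_x\Phi(xa_t,g)=\frac1{(2\pi)^{\dim\fm}}\int_{i\fm}\cK(f,z,\mu;g)\,e^{\langle\eta^*\mu,t\rangle}d\mu.$$
Proposition 3.4 allows us to interchange the integrations, and the formula follows.

For the last assertion apply (S) to $g\mapsto\Phi(x,g)$. The logarithmic derivatives of $h_z$ along $G(F_\infty)$ are smooth functions on $Y(F_\infty)$, linear in $z$. \eop

\section{Meromorphic continuation}

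\sub{5.1}
The next theorem is a variant of the technical theorems of \cite{BT1,ST,CT1}. A direct proof is given in Section 7.

Let $\fn$ be a real vector space of dimension $d$ with a Lebesgue measure. Let $v_1,\dots,v_p$ ($p\ge1$) be linear forms such that no $\mu\neq0$ satisfies $v_i(\mu)\ge0$ for all $i$. Let $\ell\in\R^p$, $\ell>0$, and $b=p-d$. Put
$$\cX(\ell)=\int_{y\ge0,\ \sum y_iv_i=0}e^{-\langle\ell,y\rangle}dy,$$
where $dy$ is the quotient of Lebesgue measure on $\R^p$ by the dual measure on $\fn^\vee$.

\begin{stm}{Theorem 5.1}
Let $g(s,\mu)$ be holomorphic for $|\Re s|<\delta$, $\|\Re\mu\|<\delta$, with $|g|\le(1+|s|)^C(1+\|\mu\|)^{-d-1}$. For $0<\Re s<\delta$ put
$$\mathcal J(s)=\frac1{(2\pi)^d}\int_{i\fn}\frac{g(s,\mu)\,d\mu}{\prod_i(s\ell_i+v_i(\mu))}.$$
Then $s^b\mathcal J(s)$ extends holomorphically to a strip $|\Re s|<\delta'$, where it is $\ll(1+|s|)^{C'}$. The constants do not depend on $g$. The value at $s=0$ is $g(0,0)\cX(\ell)$.
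\end{stm}

\sub{5.2}
Let $z^0\in\R^I_{\ge0}$ and $I^0=\{i:z^0_i=0\}$. Let $v^0:\fm\to\R^{I^0}$ be the corresponding part of $v$. We call $z^0$ {\em admissible} if $I^0\ne\emptyset$ and $v^0(\fm)\cap\R^{I^0}_{\ge0}=\{0\}$.

By Proposition 4.2, this says that $\psi(z^0)$ lies on the boundary of $\Lambda_{\rm eff}(Y)$ and that $z^0$ has maximal support among the non-negative representatives of its class. The smallest face containing $\psi(z^0)$ is then spanned by the images of the basis vectors outside $I^0$. Its codimension is
$$b=|I^0|-\dim v^0(\fm).$$

\begin{stm}{Theorem 5.2}
Let $z^0$ be admissible, $\ell>0$ and $0<\vartheta<1$. Fix a level. There is $\delta>0$ such that, for all $\vartheta$-H\"older functions $f$ of this level, $s^bZ(f,z^0+s\ell)$ is holomorphic in $\Re s>-\delta$ and is $\ll\|f\|_\vartheta(1+|s|)^C$.
\end{stm}

\pf Let first $f$ be a test function. It suffices to treat the integral in Proposition 4.4. Put $z=z^0+s\ell$, $w=z+v(\mu)$ and
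\begin{equation}\label{g}
g(s,\mu)=\prod_{i\in I^0}w_i\cdot\int_K\int_{[M]^1}\cK(f,z,\mu;mk)\,\cC(\varphi,w_W;mk)\,dm\,dk.
\end{equation}
For small $\Re s$ and $\Re\mu$, the $w_i$ with $i\notin I^0$ are bounded away from zero. Take $\beta$ as in Proposition 3.4, and so small that $\|m_0\|^\beta$ is integrable over the Siegel set of $M_0$. Apply Proposition 2.2 with this $\beta$. By (\ref{fibre}), $g$ is holomorphic for small $\Re s$ and $\Re\mu$. For each $N$ it satisfies
$$g(s,\mu)\ll\|f\|_n(1+|s|)^C(1+\|\mu\|)^{-N}$$
with suitable $n$ and $C$. Write $\fm=\ker v^0\oplus\fn$, integrate $g$ over $i\ker v^0$, and apply Theorem 5.1. This proves the assertion in a half-plane $\Re s\ge-\delta_0$, with $\|f\|_n$ in place of $\|f\|_\vartheta$.

By mollification, a H\"older function is a sum $\sum_{j\ge0}f_j$ of test functions of the same level, with
$$\|f_j\|_0\ll2^{-j\vartheta}\|f\|_\vartheta,\qquad\|f_j\|_n\ll2^{jn}\|f\|_\vartheta.$$
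Let $\epsilon=\vartheta\delta_0/2n$. The function $s^b(1+s)^{-C}Z(f_j,z^0+s\ell)$ is $\ll2^{jn}\|f\|_\vartheta$ on $\Re s=-\delta_0$. By absolute convergence it is $\ll2^{-j\vartheta}\|f\|_\vartheta$ for $\Re s\ge\epsilon$. By the three lines theorem it decreases geometrically in $j$, uniformly for $\Re s\ge-\vartheta\delta_0/4(n+1)$. It remains to sum over $j$. \eop

\sub{5.3}
Let $L$ be big. Then $a>0$, because $-K_Y$ is big. Choose an admissible $z^0$ with $\psi(z^0)=a[L]+[K_Y]$ and put $\ell=(\kappa+z^0)/a$. Then $\ell>0$ and $\psi(\ell)=[L]$. The positive functional
$$f\mapsto\lim_{s\to0^+}s^bZ(f,z^0+s\ell)$$
on H\"older functions is given by a finite measure $\nu_\ell$ on $Y(\A)$. With $u$ as in (\ref{ratio}) put $\nu_\cL=u^a\nu_\ell$. In Section 6 we compute this measure and show that it is non-zero. We assume this for the moment.

\medskip\noindent{\em Proof of Theorem 1.2 a) and b).} We have
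$$\sum_{y\in Y^o(F)}f(y)H_\cL(y)^{-s}=Z(fu^s,z^0+(s-a)\ell).$$
Let $\cL$ and $f>0$ be H\"older. Then $fu^s$ depends holomorphically on $s$ and has H\"older norm $\ll1+|s|$. By Theorem 5.2, the series times $(s-a)^b$ is holomorphic and of polynomial growth in $\Re s>a-\delta$. Its value at $s=a$ is $\int f\,d\nu_\cL>0$.

For a Dirichlet series with non-negative coefficients and these properties, the Tauberian theorem in the appendix of \cite{CT1} gives the summatory function as $B^aQ(\log B)+O(B^{a-\delta'})$. The polynomial $Q$ has degree $b-1$ and leading coefficient $\int f\,d\nu_\cL/(a(b-1)!)$. This proves b), and a) for such $\cL$ and $f$.

The general case of a) follows by linearity and monotonicity, since $f$ and $u$ can be approximated uniformly from above and below by test functions. \eop

\section{Computation of asymptotic constants}

We keep the notation of 5.3. Both sides of the formulas to be proved are multiplied by $u^a$ when the metric changes. So we may assume $H_\cL=H_\ell$.

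\sub{6.1}
For $E\subset I_W$ let $Q_E\supset P$ be the parabolic subgroup whose character group has the basis $\omega_i$, $i\notin E$. Let $U_E$ be its unipotent radical and $M_E\supset M$ its Levi subgroup. Let $G_E$ be the product of the $F$-simple factors of $(M_E)_{\rm der}$ which are not contained in $P$. Then $N_E=G_EU_E$ is normal in $Q_E$ and contains $U$. We have $Q_E=PG_E$ and $N_{I_W}=G'$. Every $F$-simple factor of $M_{\rm der}$ either lies in $G_E$ or commutes with it.

Now take $E=I^0\cap I_W$ and $I^0_X=I^0\cap I_X$. Call $e$ {\em polar} if its orbit belongs to $I^0_X$. Call $R_j$ {\em active} if some $i\in I_X^0$ meets $\{j\}$, or if one of the two copies of $R_j$ in $M_{\rm der}$ lies in $G_E$.

Let $R_*\subset R$ be the connected normal subgroup determined by two conditions. Its simple factors are the images of the active $R_j$. Its image in $R^{\rm ab}$ is generated by the polar $e$ and the image of $P\cap G_E$. Then the polar $e$ are trivial in $R/R_*$, and $P\cap G_E$ acts trivially on $R/R_*$. Both facts can be checked on the adjoint and abelian quotients. So $Q_E$ acts on $R/R_*$ through $Q_E/N_E$, and we obtain a morphism
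$$\Pi:Y^o\to(R/R_*)\times^{Q_E}G.$$
It plays the role of the $\cL$-primitive fibration of \cite{BT3}. We call $L$ {\em primitive} if the target is a point, that is, if $E=I_W$ and $R_*=R$.

\begin{stm}{Lemma 6.1}
There are $z^1\in\R^I_{\ge0}$, vanishing on $I^0$, and an immersion of the target of $\Pi$ in a projective space, with height $H'$, such that $H'(\Pi(y))\ll H_{z^1}(y)$ on $Y^o(F)$. If $aL+K_Y$ has Iitaka dimension zero, then $L$ is primitive.
\end{stm}

\pf The target is affine over $Q_E\backslash G$. So it is immersed by finitely many sections of a multiple of the bundle attached to $\sum_{i\in I_W\setminus E}\omega_i$. By 3.1, $\Pi$ is regular at the generic point of $D_e$ for polar $e$. Hence these sections pull back to sections on $Y$ of a bundle $\psi(z^1)$, with $z^1$ as stated. Their local norms are bounded, and at most $1$ at almost all places. This gives the inequality.

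Finally, $z^1$ is at most a multiple of $z^0$. If the Iitaka dimension is zero, the sections are therefore proportional. \eop

\sub{6.2}
In 6.2--6.4 we assume that $L$ is primitive. Put $Y^\flat=Y\setminus\bigcup_{i\notin I^0}D_i$, and let $X^\flat\subset X$ be the corresponding open set. A character of $\bar R$ which kills the polar $e$ and the image of $\bar P$ is trivial. So $v^0$ is injective and $\bar Y^\flat$ has only constant units.

On $Y^\flat$ we have $-K\simeq aL$ as $\Q$-line bundles. Thus $\cL$ defines measures $\tau_v$ on $Y^\flat(F_v)$. Following \cite{Pe,BT3} put
$$\tau_\cL=L^*(1,\Pic\bar Y^\flat)\,|{\rm disc}\,F|^{-\dim Y/2}\prod_vL_v(1,\Pic\bar Y^\flat)^{-1}\tau_v.$$
Here $L^*$ is the leading coefficient of the Artin $L$-function, and $L_v=1$ for $v\mid\infty$. Let $\Lambda\subset\Pic(Y^\flat)_\R$ be the image of the effective cone. Put
$$\alpha(L)=\frac1{|\Pic(Y^\flat)_{\rm tors}|}\int_{\Lambda^\vee}e^{-\langle L,y\rangle}dy,$$
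with $dy$ normalized by the lattice $\Pic(Y^\flat)^\vee$.

Let $\chi$ be a character as in (\ref{abelian}). The commutator map factors through $R_{\rm ad}\times R_{\rm ad}\to R^{\rm sc}$. Hence $\chi(x\cdot p)=\chi(x)\chi_P(p)$ for an automorphic character $\chi_P$ of $P$, which is trivial on $A_MM_{\rm der}(\A)$. Let $\cU$ be the group of those $\chi$ with $\chi_P=1$ and $\chi_i=1$ for all $i\in I^0_X$. For $\chi\in\cU$ we put $\chi([x,g])=\chi(x)$.

\begin{stm}{Lemma 6.2}
For every test function $f$,
$$\int f\,d\nu_\cL=\alpha(L)\,|\Sha^1(R)|\sum_{\chi\in\cU}\int f\chi\,d\tau_\cL.$$
\end{stm}

\pf We evaluate (\ref{g}) at the origin. Let $\cK^*$ be the value of $\prod_{i\in I^0_X}w_i\cdot\cK$ at $(z,\mu)=(z^0,0)$. By Proposition 2.2,
$$g(0,0)=\int_K\int_{[M]^1}\cK^*(mk)\varphi'(mk)\,dm\,dk.$$
Decompose $\cK^*$ as in 3.5. Let $J\neq\emptyset$ and $j\in J$. If some $i\in I_X^0$ meets $\{j\}$, then $\cK^*_J=0$. Otherwise a copy of $R_j$ lies in $G'$, because $R_j$ is active. Then $\cK^*_J$ has average zero over this copy, while $\varphi'$ is invariant under it. So only $J=\emptyset$ contributes. By (\ref{abelian}),
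$$\cK^*_\emptyset(g)=\frac1{\tau(R)}\sum_\chi\hat\Phi(\chi,g),\qquad\hat\Phi(\chi,g)=\lim_{z\to z^0}\prod_{i\in I^0_X}z_i\int_{R(\A)}\Phi(x,g)\chi(x)\,dx,$$
where $\chi_i=1$ for all $i\in I^0_X$.

We have $\hat\Phi(\chi,pg)=\chi_P(p)^{-1}|p|^{2\rho_P}\hat\Phi(\chi,g)$. Since $M=(M\cap G')\times G''$ and $\tau(M\cap G')=1$, the integral of $\chi_P(m)^{-1}\varphi'(mk)$ over $[M]^1$ is $\int_{[G]}\varphi$ if $\chi_P=1$, and zero otherwise. Thus
$$g(0,0)=\frac1{\tau(R)}\int_{[G]}\varphi\cdot\sum_{\chi\in\cU}\int_K\hat\Phi(\chi,k)\,dk.$$
For $\chi\in\cU$ the functional $\Phi\mapsto\int_K\hat\Phi(\chi,k)dk$ is $G(\A)$-invariant. Applying it to the identity (S) removes the smoothing, and Theorem 5.1 gives
$$\int f\,d\nu_\cL=\frac{\cX(\ell)}{\tau(R)}\sum_{\chi\in\cU}\int_K\hat\Phi(\chi,k)\,dk.$$

By Proposition 4.2 c) and 2.1, the local factors of $h_{\kappa+z^0}(x,k)\,dx\,dk$ are the measures $\tau_v$, apart from convergence factors. The measure $dx$ contributes those of the virtual module $-X^*(\bar R)$, and $dk$ those of $X^*(\bar P)$. By the Euler product in Lemma 3.3, the limit contributes those of the $\zeta_{F_i}$, $i\in I^0_X$, and the resulting product converges absolutely. By Proposition 4.2 a) over $\bar F$, these factors combine to those of $\Pic\bar Y^\flat$. Hence $\int_K\hat\Phi(\chi,k)dk=\int f\chi\,d\tau_\cL$.

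It remains to compare normalizations. Let $D=\Z^{I^0}/X^*(R)$. The map $\Z^{I^0}\to X^*(R)^\vee$ has kernel $D^\vee$ and cokernel of order $|D_{\rm tors}|$. So the measure in $\cX(\ell)$ gives $D^\vee$ covolume $|D_{\rm tors}|^{-1}$. By Proposition 4.2 a),
$$[D^\vee:\Pic(Y^\flat)^\vee]=|\Pic R|\,|D_{\rm tors}|\big/|\Pic(Y^\flat)_{\rm tors}|.$$
Therefore $\cX(\ell)=|\Pic R|\,\alpha(L)$, and the formula for $\tau(R)$ concludes the proof. \eop

\sub{6.3}
Let $\Br_e$ denote the group of algebraic Brauer classes which vanish at the base point. Thus $\Br_eY^\flat\simeq\Br_1(Y^\flat)/\Br F$.

\begin{stm}{Lemma 6.3}
The elements of $\cU$ have finite order. The Brauer--Manin pairing $A\mapsto e^{2\pi i\langle A,\cdot\rangle}$ maps $\Br_eY^\flat$ onto $\cU$, with kernel of order $|\Sha^1(R)|$.
\end{stm}

\pf The polar $e$ and the image of $P$ generate $R^{\rm ab}$. So any $\chi\in\cU$ has zero differential at the infinite places. It has finite order by the finiteness of class numbers.

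For a torus $T$ one has $\Br_eT=H^2(F,X^*(\bar T))$. By Tate--Nakayama duality this group maps onto the group of finite order characters of $[T]$. The kernel consists of the locally trivial classes, and it is zero if $T$ is quasi-trivial. With $T$ as in 3.3, \cite[6.6, 6.9--6.11]{Sa} gives
$$\Br_e\tilde R=\Br_eT,\qquad\Br_eR=\ker(\Br_e\tilde R\to\Br_eZ),$$
$$\Br_eP=\Br_eM^{\rm ab},\qquad\Br_eY^o=\ker(\Br_eR\to\Br_eP).$$
The last identification is by pull-back to $R\times G$. Hence $\Br_eR$ maps onto the group of finite order characters of $R(F)R^{\rm sc}(\A)\backslash R(\A)$. The kernel consists of the locally trivial classes and has order $|\Sha^1(R)|$ by \cite[8.5]{Sa}. Since $M^{\rm ab}$ is quasi-trivial, a class $A$ with character $\chi$ descends to $Y^o$ if and only if $\chi_P=1$.

The map $X^\flat\times G\to Y^\flat$ has local sections. So such a class extends to $Y^\flat$ if and only if its residues along the divisors $D_i\subset X$, $i\in I^0_X$, vanish. Over the completion of $F(X)$ along $D_i$, lift the generic point of $R$ to $\tilde R$, and let $t$ be its image in $T$. There the class is the cup product $A\cup t$. Its residue is $A\cup{\rm ord}(t)\in H^2(F_i,\Z)$, and this group injects into $H^1(F(D_i),\Q/\Z)$. By 3.1, ${\rm ord}(t)$ is the image of $\tilde e$, up to a cocharacter of $Z$. So the residue is the pull-back of $A$ to ${\rm Res}_{F_i/F}{\bf G}_m$. It vanishes if and only if $\chi_i=1$. \eop

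\sub{6.4}
If $\Pic\bar Y^\flat$ has torsion, then $\Br_eY^\flat$ may be infinite. A sum of measures over this group will mean the weak limit of the sums over its finite subgroups. Constants of a similar shape occur for Campana points in \cite{CLTT}.

\begin{stm}{Theorem 6.4}
If $L$ is primitive, then
\begin{equation}\label{const}
\nu_\cL=\alpha(L)\sum_{A\in\Br_1(Y^\flat)/\Br F}e^{2\pi i\langle A,\cdot\rangle}\,\tau_\cL,
\end{equation}
and this measure is non-zero.
\end{stm}

\pf For a given test function $f$, the functions $\Phi(\cdot,k)$, $k\in K$, are invariant under one open subgroup of $R(\A_f)$. Only those $\chi\in\cU$ which are trivial on this subgroup contribute to Lemma 6.2, and they form a finite group. By Lemma 6.3, for all sufficiently large finite subgroups $\mathcal B\subset\Br_eY^\flat$,
$$\int f\,d\nu_\cL=\alpha(L)\sum_{A\in\mathcal B}\int fe^{2\pi i\langle A,\cdot\rangle}d\tau_\cL=\alpha(L)\,|\mathcal B|\int_{Y^\flat(\A)^{\mathcal B}}f\,d\tau_\cL.$$
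This gives (\ref{const}). The set $Y^\flat(\A)^{\mathcal B}$ is open and contains the base point, so it has positive measure. \eop

\medskip
For $L=-K_Y$ we have $Y^\flat=Y$. Since $\bar Y$ is rational, $\Br Y/\Br F=H^1(F,\Pic\bar Y)$ is finite, and
$$\nu_\cL=\alpha(L)\,|H^1(F,\Pic\bar Y)|\;\tau_\cL|_{Y(\A)^{\Br}}.$$
This is Peyre's prediction \cite{Pe}, with the cohomological factor of \cite{BT1}.

\sub{6.5}
We return to an arbitrary big $L$.

\begin{stm}{Theorem 6.5}
Every fibre of $\Pi$ which contains a rational point is the open orbit $Y_*^o$ of a variety $Y_*$ as in 1.2, and its inclusion extends to a morphism $\iota:Y_*\to Y$. The bundle $\iota^*L$ is big and primitive, with the same $a$ and $b$ as $L$. One has
$$\nu_\cL=\sum\iota_*\nu_{\iota^*\cL},$$
the sum being taken over all these fibres. In particular the sum converges, and $\nu_\cL\ne0$.
\end{stm}

\pf Translating by $G(F)$ and conjugating $\eta$ by an element of $R^\natural(F)$, we may assume that the fibre contains $[1,1]$. Let $G_*$ be the product of $G_E$ with those copies in $M_{\rm der}$ of active factors which do not lie in $G_E$. Put $P_*=P\cap G_*$. This group acts on $R_*$ through a homomorphism to $R_*^\natural$ whose image contains the derived group. Since $Q_E=PG_E$, the fibre is $R_*\times^{P_*}G_*$.

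Take the closure of $R_*$ in the product of $X$ with the wonderful compactification of $(R_*)_{\rm ad}$, and let $X_*$ be an equivariant resolution. Put $Y_*=X_*\times^{P_*}G_*$. Each cone in the fan of $X_*$ lies in a cone of the fan of $X$. The polar $e$ are cocharacters of $R_*$, so they generate rays of both fans.

We compute $a\iota^*L+K_{Y_*}$. The restriction of $2\rho_P$ to $P_*$ is $2\rho_{P_*}$, and the $\omega_i$ with $i\notin E$ restrict trivially. So the coordinates coming from the base, which are indexed by $E$, are zero. If $e'$ generates a ray of the fan of $X_*$, then $\langle2\rho_R,e'\rangle=\langle2\rho_{R_*},e'\rangle$. By 3.1 the coefficient of $D_{e'}$ is
$$\sum_en_e(e')(1+z^0_e)-1.$$
This is non-negative, and it vanishes exactly when $e'$ is one of the polar $e$. Thus the class is represented by a non-negative vector whose zero set is again $I^0$.

The map $v^0$ factors through the surjection $X^*(R)_\R\to X^*(R_*)_\R$, so its image is the same for $Y$ and for $Y_*$. Hence this vector is admissible, $\iota^*L$ is big, and $a$ and $b$ are unchanged. Primitivity follows from the definition of $R_*$.

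Any finite set of fibres therefore contributes to the limit defining $\nu_\cL$ the sum of the corresponding measures. By Lemma 6.1, the points with $H'(\Pi(y))\le B_0$ lie in finitely many fibres. The remaining points satisfy, for real $s>a$,
$$\sum_{H'(\Pi(y))>B_0}H_\ell(y)^{-s}\ll B_0^{-\epsilon}\,Z(1,z^0-\epsilon z^1+(s-a)\ell).$$
For small $\epsilon>0$ the vector $z^0-\epsilon z^1$ is admissible with zero set $I^0$. By Theorem 5.2 the right side is $\ll B_0^{-\epsilon}(s-a)^{-b}$. Now let $B_0\to\infty$. \eop

\medskip
Together with Lemma 6.1 and Theorem 6.4, this completes the proof of Theorem 1.2.

\sub{6.6}
Finally we remove the assumption that the compactification is toroidal.

\begin{stm}{Corollary 6.6}
Let $Y'$ be a projective $Z(R)^\circ\times G$-equivariant compactification of $Y^o$. Alternatively, let $Y'$ be a projective horospherical variety under a connected reductive $F$-group, whose open orbit $Y^o$ has a rational point. Then Theorem 1.2 a) and b) hold for every big line bundle on $Y'$. If $Y'$ is singular, then $a$, $b$ and the H\"older condition refer to a resolution. If $Y'$ is smooth, then $-K_{Y'}$ is big, and its constant and limit distribution are Peyre's.
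\end{stm}

\pf In the horospherical case, the normalizer of the stabilizer of a rational point is a parabolic $F$-subgroup, and the quotient of the two is a torus $R$. Passing to the simply connected cover of the derived group, we may write $Y^o=R\times^PG$.

In both cases let $X_{\rm ad}$ be the wonderful compactification of $R_{\rm ad}$. Let $Y$ be an equivariant resolution of the closure of $Y^o$ in $Y'\times(X_{\rm ad}\times^PG)$. It maps equivariantly to $W$, so $Y=X\times^PG$, and $X$ is smooth and toroidal. We apply Theorem 1.2 to the pull-back of $\cL$. For smooth $Y'$ the numbers $a$ and $b$ do not change under pull-back \cite{HTT}.

Let $Y'$ be smooth. The pull-back of $-K_{Y'}$ is $-K_Y+D$, where $D\ge0$ has the whole exceptional locus as its support. This class is big, $a=1$, and $D$ has Iitaka dimension zero. So $Y^\flat$ is the complement of a closed subset of codimension at least two in $Y'$. It has the same Picard group, effective cone, Brauer group and Tamagawa measure as $Y'$, and (\ref{const}) is Peyre's measure. \eop

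\section{A technical theorem}

\sub{7.1}
We prove Theorem 5.1. We may assume $\delta<1/2$ and replace $g$ by $g\cdot(1+s)^{-C-2}$. Then $g$ is uniformly integrable in the imaginary directions. Shifting contours in its Fourier transform gives
$$g(s,\mu)=\int_{\R\times\fn^\vee}\gamma(\sigma,\xi)\,e^{-s\sigma-\langle\xi,\mu\rangle}d\sigma\,d\xi,\qquad|\gamma(\sigma,\xi)|\ll e^{-\delta_1(|\sigma|+\|\xi\|)},$$
with $\gamma$ continuous and $\delta_1>0$. Write each factor $1/(s\ell_i+v_i(\mu))$ as $\int_0^\infty e^{-y_i(s\ell_i+v_i(\mu))}dy_i$. For $0<\Re s<\delta_1$, Fourier inversion in $\mu$ gives
\begin{equation}\label{J}
\mathcal J(s)=\int\gamma(\sigma,\xi)\,e^{-s\sigma}\Big(\int_{\mathcal P(\xi)}e^{-s\langle\ell,y\rangle}dy\Big)d\sigma\,d\xi,
\end{equation}
where $\mathcal P(\xi)=\{y\ge0:\sum y_iv_i=-\xi\}$.

\sub{7.2}
By hypothesis the $v_i$ span $\fn^\vee$ and satisfy a linear relation with positive coefficients. So $\mathcal P(\xi)$ is a polyhedron of dimension $b\ge1$. Let $V_\xi(t)$ be the volume of its part where $\langle\ell,y\rangle\le t$. Then $V_\xi(t)\ll t^b$, and $V_\xi(t)/t^b\to\cX(\ell)/b!$ as $t\to\infty$.

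The vertices of $\mathcal P(\xi)$ have norm $\ll\|\xi\|$. For $t\ge t_\xi=C(1+\|\xi\|)$ the truncated polyhedron has constant combinatorial type, and its vertices are affine in $t$. There $V_\xi$ agrees with a polynomial $p_\xi(t)=\sum_{j\le b}p_{\xi,j}t^j$. The bound for $V_\xi$ on $[t_\xi,2t_\xi]$ gives $p_{\xi,j}\ll t_\xi^{b-j}$, and $b!\,p_{\xi,b}=\cX(\ell)$. The inner integral in (\ref{J}) equals
$$s\int_0^\infty V_\xi(t)e^{-st}dt=\sum_{j\le b}j!\,p_{\xi,j}s^{-j}+s\int_0^{t_\xi}(V_\xi(t)-p_\xi(t))e^{-st}dt.$$
The last term is entire and $\ll|s|\,t_\xi^{b+1}e^{t_\xi|\Re s|}$. For small $|\Re s|$ every term is therefore integrable against $\gamma(\sigma,\xi)e^{-s\sigma}$. This gives the continuation and the bound. The coefficient of $s^{-b}$ is $\cX(\ell)\int\gamma=\cX(\ell)g(0,0)$. \eop

\section{Some statements on constant terms}

\sub{8.1}
The following lemma is a form of a theorem of Shi \cite{Sh}, and the method is that of Kleinbock and Margulis \cite{KM2}. We give the proof because we need uniformity for functions without compact support.

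\begin{stm}{Lemma 8.1}
Suppose that $P$ contains no $F$-simple factor of $G$, and fix a level. There are $n$ and $\delta$ such that, for functions $\varphi$ on $[G]$ of this level and for $t\ge0$,
$$\Big|\varphi_U(a(t))-\int_{[G]}\varphi\Big|\ll\|\varphi\|_n\,e^{-\delta\min_it_i}.$$
Here $\|\varphi\|_n$ is the supremum of the left invariant derivatives of order at most $n$.
\end{stm}

\pf By strong approximation we may work on an arithmetic quotient $\Gamma_0\backslash G(F_\infty)$. The image of $[U]$ is a compact orbit of $U(F_\infty)$. For a point $x$ of the quotient let $\|x\|$ be the least norm of a representative. We first show that
\begin{equation}\label{nondiv}
{\rm vol}\{u\in[U]:\|ua(t)\|>B\}\ll B^{-\delta}\qquad(t\ge0).
\end{equation}

Write $\log a(t)^{-1}$ in terms of the simple coroots, at each complex embedding of $F$. The coefficients of the coroots outside $M$ are non-negative. The remaining part is then dominant for $M$, so its coefficients are non-negative too. In any finite-dimensional representation, $A_M$ acts on the $U$-fixed vectors by restrictions of dominant weights. Hence $a(t)^{-1}$ has eigenvalues at least $1$ on these vectors.

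Let $\mathfrak g_\Z$ be a rational $\Gamma_0$-stable lattice in $\mathfrak g=\Lie G(F_\infty)$. Let ${\rm pr}$ be an $A_M$-equivariant projection of $\bigwedge^k\mathfrak g$ onto its $U$-fixed vectors. Let $\mathcal D\subset U(F_\infty)$ be the exponential of a ball, large enough to cover the compact orbit. The span of any non-zero $U$-orbit contains a non-zero fixed vector. So $\xi\mapsto\sup_{u\in\mathcal D}\|{\rm pr}(\Ad(u)^{-1}\xi)\|$ is a norm. Therefore
$$\sup_{u\in\mathcal D}\|\Ad(ua(t))^{-1}\xi\|\gg1\qquad\text{for all }0\ne\xi\in\textstyle\bigwedge^k\mathfrak g_\Z.$$
For polynomial maps of bounded degree with this property, \cite[Theorem 5.2]{KM1} states that the set of $u\in\mathcal D$ for which $\Ad(ua(t))^{-1}\mathfrak g_\Z$ has a non-zero vector shorter than $\epsilon$ has measure $\ll\epsilon^\delta$. By reduction theory this implies (\ref{nondiv}).

Next choose $t^0$ such that, with $b_\sigma=a(\sigma t^0)$, the map $u\mapsto b_\sigma^{-1}ub_\sigma$ expands $U(F_\infty)$ for $\sigma>0$. Fix $\omega\in C_c^\infty(U(F_\infty))$ of integral one. We claim that
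\begin{equation}\label{mix}
\int\omega(u')\varphi(xu'b_\sigma)\,du'=\int\varphi+O\big(\|\varphi\|_n\|x\|^Ce^{-\delta\sigma}\big).
\end{equation}
Thicken $\omega$ by a bump function of radius $r$ on the opposite parabolic subgroup. That subgroup is not expanded, so the integral changes by $O(r\|\varphi\|_1)$. It becomes a matrix coefficient of $\varphi$ with a function of integral one and of Sobolev norm $\ll(\|x\|/r)^C$. The flow $b_\sigma$ is non-trivial in every simple factor, so it is exponentially mixing by $(\tau)$. Taking for $r$ a small power of $e^{-\sigma}$ gives (\ref{mix}).

Finally let $\sigma=c\min t_i$, with $c>0$ so small that $t'=t-\sigma t^0\ge0$. By the invariance of the measure on $[U]$,
$$\varphi_U(a(t))=\int_{[U]}\int\omega(u')\varphi(ua(t')u'b_\sigma)\,du'\,du.$$
Apply (\ref{mix}) where $\|ua(t')\|\le e^{\delta\sigma/2C}$, and (\ref{nondiv}) to the remaining $u$. \eop

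\sub{8.2}
{\em Proof of Proposition 2.2.} For $E\subset I_W$ we use the groups of 6.1 and put
$$\varphi^E(t)=\int_{[N_E]}\varphi(h\,a(t)mc)\,dh.$$
Write $t=t_E+t_{E^c}$. Since $a(t_E)\in G_E(\A)$, the function $\varphi^E$ depends only on $t_{E^c}$. It is bounded. We have $\varphi^\emptyset(t)=\varphi_U(a(t)mc)$ and $\varphi^{I_W}=\varphi'(mc)$.

Consider the function $h\mapsto\varphi_{U_E}(h\,a(t_{E^c})mc)$ on $[G_E]$. Its level can be chosen independently of $t$, $m$ and $c$. Its $C^n$-norm is $\ll\|m\|^Ce^{C\|t_{E^c}\|}$. Since $U=(U\cap G_E)U_E$, Lemma 8.1 for $G_E$ gives, for $t_E\ge0$,
$$|\varphi^\emptyset(t)-\varphi^E(t)|\ll\|m\|^C\exp\big(C\|t_{E^c}\|-\delta\min_{i\in E}t_i\big).$$
In particular $\varphi^E$ is the limit of $\varphi^\emptyset$ as the coordinates in $E$ tend to infinity. So it vanishes unless $t_{E^c}\ge-C$. Taking this limit in the estimate for a set $E'\supsetneq E$ gives, for $t_{E'\setminus E}\ge0$,
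\begin{equation}\label{step}
|\varphi^E(t)-\varphi^{E'}(t)|\ll\|m\|^C\exp\big(C\|t_{E'^c}\|-\delta\min_{i\in E'\setminus E}t_i\big).
\end{equation}

Define
$$\Delta_E(t_{E^c})=\sum_{E'\supset E}(-1)^{|E'\setminus E|}\,{\bf 1}[t_{E'\setminus E}\ge0]\,\varphi^{E'}(t).$$
This function is bounded and supported in $t_{E^c}\ge-C$. By M\"obius inversion,
\begin{equation}\label{moebius}
\varphi^\emptyset(t)=\sum_E{\bf 1}[t_E\ge0]\,\Delta_E(t_{E^c}).
\end{equation}

We claim that $\Delta_E\ll\|m\|^Ce^{-\delta\|t_{E^c}\|}$. Let $t_{E^c}\ge-C$ have large norm, and arrange its coordinates in decreasing order. Fix a large constant $C_1$. Let $E_1$ be the initial segment which ends at the first place where the next coordinate is less than $1/C_1$ times the current one. If there is no such place, let $E_1=E^c$. Put $t_*=\min_{i\in E_1}t_i$. Then $t_*\gg\|t_{E^c}\|$, and the other coordinates are at most $t_*/C_1+O(1)$ in absolute value.

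If $C_1$ is large enough, (\ref{step}) allows us to replace each $\varphi^{E'}$ in $\Delta_E$ by $\varphi^{E'\cup E_1}$, with an error $\ll\|m\|^Ce^{-\delta t_*/2}$. The resulting sum is zero, because adding or removing a fixed element of $E_1$ cancels its terms in pairs. This proves the claim.

Combining the claim with $\Delta_E\ll1$, we obtain for every $\beta>0$ a $\delta>0$ such that
$$\Delta_E\ll\|m\|^\beta e^{-2\delta\sum_{i\notin E}|t_i|}.$$
So the Laplace transform $\hat\Delta_E(\lambda_{E^c})$ is holomorphic and $\ll\|m\|^\beta$ for $\Re\lambda>-\delta$. By (\ref{moebius}),
$$\prod_{i\in I_W}\lambda_i\cdot\cC(\varphi,\lambda;mc)=\sum_E\ \prod_{i\notin E}\lambda_i\cdot\hat\Delta_E(\lambda_{E^c}).$$
This gives the continuation and the bound. At $\lambda=0$ only the term $E=I_W$ remains, and it equals $\varphi'(mc)$. \eop

\end{document}
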